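\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}\newcommand{\ii}{\mathrm{i}}\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cF}{\mathcal{F}}\newcommand{\sA}{\mathsf{A}}
\newcommand{\lt}{\rightsquigarrow}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ai}{Ai}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

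\begin{document}
\title{Universality of the moment generating function\\ of determinantal point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The exponential moments of the counting function have been computed separately for the sine, Airy, Bessel, Pearcey and tacnode processes, and the answers all have the same form. We prove that this form is universal. It holds for determinantal processes on the line or on a lattice, at one or several times, whose equal-time kernels are bounded idempotents and whose kernel is asymptotically an oscillating Cauchy kernel. The kernel need not be Hermitian or integrable. The formula includes the constant term and is valid for complex exponents with $|\im u|<\pi$. As applications, we obtain the multi-time moment generating functions of the tacnode process and of the Airy line ensemble, and Fisher--Hartwig asymptotics for the height function of the Aztec diamond.
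\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}
Determinantal point processes (DPPs) describe eigenvalues of random matrices, non-intersecting paths and random tilings. In these models the number of particles in a long interval has a logarithmically small variance. Finer information is contained in its exponential moments, which give the gap probabilities of the thinned process and lead to global rigidity bounds \cite{CC21}.

For the classical scaling limits these moments are known up to and including the constant term. This was achieved in \cite{BW,Ch1} for the sine process, in \cite{BB,CC20} for the Airy process, in \cite{Ch2} for the Bessel process, in \cite{CC21} for the Wright and Meijer-$G$ processes, in \cite{DXZ,CM} for the Pearcey process, and in \cite{YZ,Xu} for the tacnode process. Let $\cN(f)$ be the sum of $f$ over all particles, where $f$ is a step function with well separated jumps $u_1,\dots,u_m$. In each case
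\begin{equation}\label{form}
\E\, e^{\cN(f)-\E\cN(f)}\sim\exp\Big(\frac12\sum_j v_ju_j^2+\sum_{j<k}\cG_{jk}u_ju_k\Big)\prod_jG\Big(1+\frac{u_j}{2\pi\ii}\Big)G\Big(1-\frac{u_j}{2\pi\ii}\Big),
\end{equation}
where $G$ is Barnes' function, $v_j$ grows logarithmically and $\cG_{jk}$ is bounded. Each proof is tied to one kernel, and all but \cite{BW} analyze a Riemann--Hilbert (RH) problem for the deformed determinant. Having treated the tacnode case, Xu \cite[after Theorem 2.5]{Xu} expressed the expectation that this form is universal. We prove that it is.
\medskip

\noindent{\bf Universality.} Theorem \ref{main} derives \eqref{form} from asymptotics of the \emph{undeformed} kernel. It identifies $\cG$ as a Green function, and expresses $v_j$ through the local density and the regular part of $\cG$. At edges and singular points only a mean square estimate is needed. Theorem \ref{integrable} shows that the hypotheses hold for a general class of integrable kernels, which contains the Airy and tacnode kernels.
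\medskip

\noindent{\bf Several times and lattice models.} The method does not use an RH problem for the moments, so it also applies to extended kernels and to lattices. Theorem \ref{multi} gives \eqref{form} for the extended tacnode process, the Airy line ensemble and the Aztec diamond. To our knowledge all three formulas are new. Gaussian free field limits are known for tilings and interlacing particles \cite{Ken,BF,Dui,BG}, and for the Airy line ensemble \cite{DFZ,GZ}, but they do not reach exponential moments at points. Space-time Fisher--Hartwig asymptotics were obtained for stationary matrix dynamics in \cite{BoFa,Kel}. Electric correlators of dimers with a flat limit shape were studied in \cite{Dub}.
\medskip

\noindent{\bf Method.} We split $f$ into a smooth part and small neighbourhoods of the jumps. Tilting by the smooth part changes the kernel by a compact operator with a limit. Near a jump, the tilted kernel is a trace class perturbation of the sine kernel. The ratio of the two determinants therefore converges, and the algebra of the Cauchy operator forces the limit to be Gaussian. The only determinant asymptotics we import are those of a Toeplitz determinant with two jumps.

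Separating a singularity from a smooth factor goes back to Basor's localization theorem \cite{Bas}, and our operator limits are modelled on the theory of finite sections \cite{BS}. Tilted kernels appear in \cite{Buf}. The role of the Cauchy kernel in height fluctuations was found by Kenyon \cite{Ken}. Universality of the higher cumulants was predicted for trapped fermions in \cite{SLMS}.

Our error term is $o(1)$, whereas the RH method gives rates. We centre by the exact mean, and we keep the jumps macroscopically separated.

\paragraph{Notations.}
\begin{itemize}
\item $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms, and $\det_2(1+T)=\det(1+T)e^{-\tr T}$ is the regularized determinant \cite{Sim}.
\item Functions are identified with multiplication operators, $\chi_A$ is the indicator of $A$, and $\sigma_g=e^g-1$.
\item The indices $a,b$ take the values $\pm1$. We put $\mathsf G(u)=G(1+\frac u{2\pi\ii})G(1-\frac u{2\pi\ii})$.
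\item On an oriented contour, $\cC\psi(z)=\frac1{2\pi\ii}\int\frac{\psi(w)\dif w}{w-z}$, with boundary values $\cC_+\psi$ from the left and $\cC_-\psi$ from the right.
\end{itemize}

\section{Statement of main results}
\subsection{Kernels of Cauchy type}\label{setting}
Let $X$ be a disjoint union of finitely many copies $X_1,\dots,X_p$ of $\R$, called \emph{slices}. In the examples they correspond to different times. Let $n\to\infty$ along a sequence of real numbers. For each $n$ we are given a DPP on $X$ with kernel $K=K_n$ relative to a measure $\mu_n$. This is either Lebesgue measure (the \emph{continuous case}) or the measure with mass $1/n$ at each point of $n^{-1}\Z$ (the \emph{lattice case}). We write $H_n=L^2(X,\mu_n)$, and $K_{ij}$ for the blocks of $K$.

The asymptotics of $K$ are described by the following data.
\begin{itemize}
\item A finite union of open intervals $L\subset X$, the \emph{liquid region}.
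\item Real smooth phases $\varphi_n$ on $L$ with $\varphi_n'/n\to\kappa$ in $C^\infty_{\rm loc}(L)$. We require $\kappa>0$, and $\kappa<\pi$ in the lattice case. Thus $n\kappa/\pi$ is the density.
\item Smooth immersions $\Omega_\pm$ of $L$ into a finite disjoint union of copies of $\C$, such that $(a,x)\mapsto\Omega_a(x)$ is injective.
\item Smooth functions $m_\pm$ on $L$ with $|m_a|^2/|\Omega_a'|$ bounded above and below.
\end{itemize}
Orient $\Omega_-(L)$ by increasing $x$ and $\Omega_+(L)$ by decreasing $x$. Let $\Gamma_j$ be the closure of the curves coming from $X_j$, and $\Gamma=\bigcup\Gamma_j$. We assume that the $\Gamma_j$ are disjoint, and that each is a finite union of oriented piecewise $C^1$ curves which are closed or end in two straight rays. We also assume that $\Gamma$ has finitely many points outside $\Omega_\pm(L)$, called \emph{vertices}, and that $\Omega_a(x)\mapsto x$ extends to a continuous map $\pr:\Gamma\to X$. A finite union $E$ of closed intervals is \emph{$\Gamma$-bounded} if $\pr^{-1}(E)$ is bounded.

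For $x,y\in L$ put
\begin{equation}\label{Pab}
P_{ab}(x,y)=\frac1{2\pi\ii}\frac{m_a(x)}{m_b(y)}\frac{b\,\Omega_b'(y)}{\Omega_a(x)-\Omega_b(y)},\qquad
K^0_n(x,y)=\sum_{a,b}e^{\ii a\varphi_n(x)-\ii b\varphi_n(y)}P_{ab}(x,y),
\end{equation}
and set $K_n^0=0$ off $L\times L$. Here and below, terms involving points in different copies of $\C$ are zero. The kernel $K^0_n$ is the usual sum over two pairs of saddle points. Its poles on the diagonal cancel.

The map $\psi\mapsto(m_a\,\psi\circ\Omega_a)_{a=\pm}$ identifies $L^2(\Gamma)$ with $\cH=L^2(L;\C^2)$. Under it, $P_{ab}$ is the off-diagonal kernel of $P=\cC_+$. The blocks $P_{jj}$, and the compressions of $P$ to $\Gamma$-bounded sets, are bounded \cite{BK}. Define $J=J_n:\cH\to H_n$ by
\[
(J\psi)(x)=\chi_L(x)\big(e^{\ii\varphi_n(x)}\psi_+(x)+e^{-\ii\varphi_n(x)}\psi_-(x)\big).
\]
In the lattice case $\psi_\pm(x)$ means the average over $[x,x+1/n]$.

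We say that $K_n$ is \emph{of Cauchy type} if the following conditions hold.
\begin{itemize}
\item[(H1)] The blocks $K_{jj}$ are idempotent, with norms bounded in $n$. For $\Gamma$-bounded $E$, the operator $\chi_EK\chi_E$ is trace class, and $\E e^{\cN(f)}=\det(1+\sigma_fK\chi_E)$ for bounded $f$ supported in $E$.
\item[(H2)] $\|\chi_I(K_n-K_n^0)\chi_I\|_1\to0$ for every compact interval $I\subset L$.
\item[(H3)] $\|\chi_AK_n\chi_B-J\chi_AP\chi_BJ^*\|_2\to0$ for closed intervals $A,B$ in either of two situations. In the first, they lie in different slices and both are $\Gamma$-bounded. In the second, they lie in one slice, on opposite sides of an open subinterval of $L$, and at least one is $\Gamma$-bounded.
\end{itemize}
In the continuous case (H3) says that $\iint_{A\times B}|K_n-K_n^0|^2\to0$. Before checking the conditions one may conjugate $K$ by any nonvanishing function.

\subsection{The universal formula}
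Define
\begin{equation}\label{green}
\cG(x,y)=-\frac1{4\pi^2}\sum_{a,b}ab\log|\Omega_a(x)-\Omega_b(y)|,\qquad
\cG^{\rm reg}(x)=\lim_{y\to x}\Big(\cG(x,y)+\frac{\log|x-y|}{2\pi^2}\Big).
\end{equation}
Let $\hat\kappa=\kappa$ in the continuous case and $\hat\kappa=\sin\kappa$ in the lattice case, and put
\[
v_n(x)=\frac1{2\pi^2}\log\big(2n\hat\kappa(x)\big)+\cG^{\rm reg}(x).
\]

\begin{theorem}\label{main}
Let $K_n$ be of Cauchy type and let $x_1,\dots,x_m$ be distinct points of $L$. Let $f$ be a complex step function with $\Gamma$-bounded support whose only jumps are $u_j=f(x_j+)-f(x_j-)$, and assume $|\im u_j|<\pi$. Then
\begin{equation}\label{mainf}
\E\,e^{\cN(f)-\E\cN(f)}=(1+o(1))\exp\Big(\frac12\sum_ju_j^2v_n(x_j)+\sum_{j<k}u_ju_k\cG(x_j,x_k)\Big)\prod_j\mathsf G(u_j).
\end{equation}
The error is locally uniform in the points $x_j$ and in the values of $f$.
\end{theorem}

Usually $\Omega_\pm$ are complex conjugates, with $\Omega_+$ always in the upper or always in the lower half-plane. Writing $\Omega=\Omega_+$, we then have
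\begin{equation}\label{half}
\cG(x,y)=\frac1{2\pi^2}\log\bigg|\frac{\Omega(x)-\overline{\Omega(y)}}{\Omega(x)-\Omega(y)}\bigg|,\qquad
v_n=\frac1{2\pi^2}\log\frac{4n\hat\kappa\,|\im\Omega|}{|\Omega'|}.
\end{equation}

\begin{corollary}
Let $f$ be real. Then
\[
\operatorname{Var}\cN(f)=\sum_ju_j^2\Big(v_n(x_j)+\frac{1+\gamma_E}{2\pi^2}\Big)+2\sum_{j<k}u_ju_k\cG(x_j,x_k)+o(1),
\]
where $\gamma_E$ is Euler's constant. For $k\ge2$, the cumulant of order $2k-1$ tends to $0$, and the cumulant of order $2k$ tends to
\[
(-1)^{k+1}\frac{(2k)!\,\zeta(2k-1)}{k\,(2\pi)^{2k}}\sum_ju_j^{2k}.
\]
\end{corollary}
\begin{proof}
Apply \eqref{mainf} to $tf$ for $t$ in a small complex disc. Use Cauchy's formula and the series $\log(G(1+\beta)G(1-\beta))=-(1+\gamma_E)\beta^2-\sum_{k\ge2}\zeta(2k-1)\beta^{2k}/k$.
\end{proof}

\subsection{Integrable kernels}
Consider a fixed correlation kernel $K(x,y)=F(x)^{\rm T}H(y)/(x-y)$ on $\R$, with $F,H\in L^2_{\rm loc}(\R;\C^d)$. Let $L$ be $\R\setminus\{0\}$ or $(0,\infty)$, and assume the following.
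\begin{itemize}
\item[(I1)] $\int K(x,y)K(y,w)\dif y=K(x,w)$, and $K$ is trace class on bounded intervals. If $L=(0,\infty)$, then $K$ is also trace class on left half-lines, and $F,H$ decay faster than any power at $-\infty$.
\item[(I2)] There are a diagonal matrix $\mathsf D$ with entries in $(-\frac12,\frac12)$, a number $\alpha>0$ and a real function $\varphi$ such that, for $x\in L$ with $|x|\ge1$,
\[
F=|x|^{\mathsf D}\sum_ae^{\ii a\varphi}F_a,\qquad H=|x|^{-\mathsf D}\sum_be^{-\ii b\varphi}H_b,\qquad F_a(x)^{\rm T}H_b(x)=\frac{a\delta_{ab}}{2\pi\ii}.
\]
At each infinite end of $L$, the smooth functions $F_a$, $H_b$ and $|x|^{1-\alpha}\varphi'$ have limits, the last one positive. Their derivatives $(x\partial_x)^k$, $k\ge1$, tend to zero.
\item[(I3)] When $F_a,H_b$ are replaced by these limits, $F_a(x)^{\rm T}|x/y|^{\mathsf D}H_b(y)/(x-y)$ has the form $P_{ab}(x,y)$, with $\Omega_\pm$ unbounded at the infinite ends of $L$.
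\end{itemize}
These conditions are meant to be read off from the model RH problem of the kernel.

\begin{theorem}\label{integrable}
Under {\rm(I1)--(I3)} the kernel $rK(rx,ry)$ is of Cauchy type as $r\to\infty$, with $n=r^\alpha$ and $\varphi_n(x)=\varphi(rx)$. The reflected Airy kernel satisfies {\rm(I1)--(I3)}. So does the tacnode kernel, after a conjugation, for all values of its parameters $\mathrm r_1,\mathrm r_2>0$ and $\mathrm s_1,\mathrm s_2,\tau\in\R$.
\end{theorem}

For the tacnode kernel, $\Omega=\ii\sqrt{|x|}$ up to sign, and the two half-lines go to different copies of $\C$. Hence $2\pi^2v_n(x)=\log(8\mathrm r_1(rx)^{3/2})+o(1)$ for $x>0$, and the same holds with $\mathrm r_2$ and $|x|$ for $x<0$. The choice $f=\sum u_j\chi_{(-x_j,x_j)}$ gives the centred form of \cite[Theorem 2.5]{Xu}. Complex $u_j$ and non-symmetric intervals are now allowed.

\begin{remark}
Two further checks of \eqref{half} are available; we do not write out (I1)--(I3) for them. The Pearcey data are $\Omega=e^{2\pi\ii/3}x^{1/3}$ for $x>0$, $\Omega=e^{\pi\ii/3}|x|^{1/3}$ for $x<0$, and $\kappa=\frac{\sqrt3}2|x|^{1/3}$. They give the constant $\pi^{-2}\log\frac92$ of \cite{CM}. The Meijer-$G$ data are $\Omega=e^{\pi\ii/d}x^{1/d}$ and $\kappa=x^{1/d-1}\sin\frac\pi d$. They give the constant $4d\sin^2\frac\pi d$ of \cite[Theorem 1.16]{CC21}.
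\end{remark}

\subsection{Multi-time generating functions}
We first recall three extended kernels. The \emph{Airy line ensemble}, in its stationary form, has the kernel
\[
\int_0^\infty e^{-\nu(\tau-\tau')}\Ai(\xi+\nu)\Ai(\xi'+\nu)\dif\nu\quad\text{for }\tau\ge\tau',
\]
with $-\int_{-\infty}^0$ in place of $\int_0^\infty$ for $\tau<\tau'$. It is trace class on right half-lines \cite[Section 1]{Joh}.

The \emph{extended tacnode process} \cite{FV} has parameters $\lambda>0$ and $\Sigma\in\R$. Put $\omega_+=\sqrt\lambda$, $\omega_-=1$, $c_0=(\omega_+^{-1}+\omega_-^{-1})^{1/3}$ and $\sigma_0=(\omega_++\omega_-)\Sigma/c_0$. For $\iota=\pm$ let
\begin{equation}\label{Bdef}
B^\iota_\tau(\xi,\nu)=\frac{\sqrt{c_0}}{2\pi\ii}\int\exp\Big(\frac{w^3}{3\omega_\iota}-\tau w^2-w(c_0\nu-\iota\xi+\omega_\iota\Sigma)\Big)\dif w,
\end{equation}
integrated upwards along a vertical line with $\re w>\omega_\iota\tau$. Let $\sA$ be the operator on $L^2(0,\infty)$ with kernel $\Ai(\nu+\nu'+\sigma_0)$; it satisfies $\|\sA\|<1$. With $\langle\cdot,\cdot\rangle$ the bilinear pairing in $\nu>0$, the kernel of \cite[Section 2.4]{Del} is
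\begin{equation}\label{tac}
-\chi_{\tau<\tau'}\frac{e^{-\frac{(\xi-\xi')^2}{4(\tau'-\tau)}}}{\sqrt{4\pi(\tau'-\tau)}}
+\bigg\langle\binom{B^+_\tau(\xi,\cdot)}{B^-_\tau(\xi,\cdot)},\begin{pmatrix}1&\sA\\ \sA&1\end{pmatrix}^{-1}\binom{B^+_{-\tau'}(\xi',\cdot)}{B^-_{-\tau'}(\xi',\cdot)}\bigg\rangle .
\end{equation}
For $\tau=\tau'$ it is conjugate to the RH tacnode kernel \cite[Section 2.2]{Del}.

A uniformly random domino tiling of the \emph{Aztec diamond} of order $n$ has $l$ particles in $\{0,\dots,n\}$ on its $l$-th zig-zag path. Their counting function is an affine function of the height function. By \cite[(2.6), (2.23)--(2.25)]{Joh} they form a DPP with kernel
\begin{equation}\label{aztec}
\sum_{k<0}\binom n{l+k}^{1/2}\binom n{l'+k}^{-1/2}p_{l+k}(\xi)p_{l'+k}(\xi')\quad\text{for }l\le l',
\end{equation}
with $-\sum_{k\ge0}$ in place of $\sum_{k<0}$ for $l>l'$. Here $p_k(\xi)=2^{-n/2}\binom n\xi^{1/2}\binom nk^{-1/2}c_k(\xi)$, where $c_k(\xi)$ is the coefficient of $z^k$ in $(1-z)^\xi(1+z)^{n-\xi}$. The functions $p_0,\dots,p_n$ are orthonormal, and terms with other indices are omitted.

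For distinct points $z_j$ in the upper half-plane and numbers $\Lambda_j>0$, set
\[
\cF(\vec z,\vec\Lambda,\vec u)=\prod_j\Lambda_j^{u_j^2/(4\pi^2)}\,\mathsf G(u_j)\prod_{j<k}\bigg|\frac{z_j-\bar z_k}{z_j-z_k}\bigg|^{u_ju_k/(2\pi^2)}.
\]

\begin{theorem}\label{multi}
In each case below, fix the points so that the $z_j$ are distinct; the $t_j$ may repeat. Let $\mathcal M=\E\exp\sum_ju_j(h_j-\E h_j)$. The asymptotics hold locally uniformly for $|\im u_j|<\pi$.
\begin{itemize}
\item[\rm(a)] Let $h_j$ count the points of the Airy line ensemble at time $\sqrt r\,t_j$ above $-rx_j$, where $x_j>0$. As $r\to\infty$, $\mathcal M\sim\cF(\vec z,\vec\Lambda,\vec u)$ with
\[
z_j=t_j+\ii\sqrt{x_j},\qquad\Lambda_j=8(rx_j)^{3/2}.
\]
\item[\rm(b)] Let $h_j$ count the points of the tacnode process at time $\sqrt r\,t_j$ in $(-rx_j^-,rx_j^+)$, where $x_j^\pm>\omega_\pm t_j^2$. As $r\to\infty$, $\mathcal M\sim\cF(\vec z^{\,+},\vec\Lambda^+,\vec u)\,\cF(\vec z^{\,-},\vec\Lambda^-,\vec u)$ with
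\[
z_j^\pm=t_j+\ii\sqrt{x_j^\pm/\omega_\pm-t_j^2},\qquad\Lambda_j^\pm=8\omega_\pm^2r^{3/2}(\im z_j^\pm)^3.
\]
\item[\rm(c)] Let $h_j$ count the Aztec particles on level $\lfloor nt_j\rfloor$ above $nx_j$. Assume that $(t_j,x_j)$ is inside the arctic circle, that is, $\Delta_j=1-(1-2t_j)^2-(1-2x_j)^2>0$. As $n\to\infty$, $\mathcal M\sim\cF(\vec z,\vec\Lambda,\vec u)$ with
\[
z_j=\frac{1-2x_j+\ii\sqrt{\Delta_j}}{2(1-t_j)},\qquad\Lambda_j=\frac{n\,\Delta_j^{3/2}}{2\sqrt{x_j(1-x_j)t_j(1-t_j)}}.
\]
\end{itemize}
\end{theorem}

\paragraph{Outline of the paper.} Section \ref{calc} sets up a calculus of operator limits and compares $K$ with the sine kernel. Section \ref{smooth} treats smooth test functions. The three theorems are proved in Section \ref{proofs}.

\section{Limits of oscillatory operators}\label{calc}
\subsection{Basic rules}
We have $\|J\|\le\sqrt2$, and $J^*J\to1$ weakly. Indeed, on smooth compactly supported vectors the cross terms contain $e^{\pm2\ii\varphi_n}$. They tend to zero by integration by parts, or by summation by parts in the lattice case, where $0<2\kappa<2\pi$. In particular $\|J\psi\|\to\|\psi\|$.

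For uniformly bounded operators $A_n$ on $H_n$, write $A_n\lt A$ if
\[
\|A_nJ\psi-JA\psi\|+\|A_n^*J\psi-JA^*\psi\|\to0\qquad\text{for all }\psi\in\cH.
\]
For $q=1,2$, write $T_n\lt_qT$ if $\|T\|_q<\infty$ and $\|T_n-JTJ^*\|_q\to0$. We then call $T_n$ \emph{$q$-convergent}. Limits are unique, and $\lt$ respects sums and products. If uniformly bounded functions $b_n$ converge locally uniformly off a finite set to a piecewise continuous function $b$, then $b_n\lt b$.

\begin{lemma}\label{rules}
\begin{itemize}
\item[\rm(a)] If $T_n\lt_qT$ and $A_n\lt A$, then $T_n\lt T$, $A_nT_n\lt_qAT$ and $T_nA_n\lt_qTA$. A product of two $2$-convergent sequences is $1$-convergent.
\item[\rm(b)] If $T_n\lt_1T$, then $\tr T_n\to\tr T$. If $T_n\lt_2T$, then $\det_2(1+T_n)\to\det_2(1+T)$.
\item[\rm(c)] If $A_n\lt A$ and $\sup\|A_n^{-1}\|<\infty$, then $A$ is invertible and $A_n^{-1}\lt A^{-1}$.
\item[\rm(d)] If $T_n\lt_2T$ and $1+T$ is invertible, then $1+T_n$ is invertible for large $n$, and $(1+T_n)^{-1}-1\lt_2(1+T)^{-1}-1$.
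\item[\rm(e)] Let $I\subset L$ be a compact interval and $R_{n,ab}\to R_{ab}$ in $C^\infty(I\times I)$. Then the operator with kernel $\sum_{a,b}e^{\ii a\varphi_n(x)-\ii b\varphi_n(y)}R_{n,ab}(x,y)$ on $I\times I$ is $1$-convergent to $R$.
\end{itemize}
\end{lemma}
\begin{proof}
In (a) and (b), approximate $T$ in $\|\cdot\|_q$ by finite rank operators. For these, the claims follow from the definitions and the weak convergence of $J^*J$.

In (c), $\|A\psi\|=\lim\|A_nJ\psi\|\ge c\|\psi\|$, and likewise for $A^*$. So $A$ is invertible, and $A_n^{-1}J\psi-JA^{-1}\psi=A_n^{-1}(JA-A_nJ)A^{-1}\psi\to0$. The same holds for adjoints.

In (d), put $T'=(1+T)^{-1}-1$. By (a), the products of $1+T_n$ and $1+JT'J^*$ in either order are $1+o(1)$ in $\|\cdot\|_2$.

In (e), extend $R_{n,ab}$ to a convergent sequence of smooth periodic functions. Their Fourier series are sums of rank one kernels with uniformly summable coefficients.
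\end{proof}

\subsection{The local sine kernel}
Let $I\subset L$ be a compact interval, and let $x_0$ converge to an interior point of $I$. In the lattice case we take $x_0\in n^{-1}(\Z+\frac12)$. The function $s(x)=(\varphi_n(x)-\varphi_n(x_0))/n$ converges in $C^\infty(I)$ to some $s_\infty$ with $s_\infty'=\kappa$. Define $T:L^2([-1,1])\to H_n$ and $S=TT^*$ by the kernels
\[
T(x,k)=\chi_I(x)\sqrt{\frac{\varphi_n'(x)}{2\pi}}\,e^{\ii nks(x)},\qquad
S(x,y)=\sqrt{s'(x)s'(y)}\,\frac{\sin n(s(x)-s(y))}{\pi(s(x)-s(y))}\quad(x,y\in I).
\]
Let $T_c$ denote $T$ when $\mu_n$ is replaced by Lebesgue measure. It is an isometry followed by restriction to $I$.

Let $P^0$ be the compression to $L^2(I;\C^2)$ of the following projection. In the variable $s_\infty$, it keeps the negative frequencies of $\psi_+$ and the positive frequencies of $\psi_-$.

\begin{lemma}\label{sine}
\begin{itemize}
\item[\rm(a)] In the lattice case, let $b=b_n$ be supported in a fixed compact subset of the interior of $I$. Suppose that $b$ is smooth off $x_0$, with one-sided derivatives of each order bounded in $n$, and let $[b]$ be its jump at $x_0$. Then
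\[
\big\|T^*bT-T_c^*bT_c-[b]\,\Theta_{\kappa(x_0)}\big\|_1\to0,\qquad
\Theta_\kappa(k,k')=\frac{\ii\kappa}{2\pi}\sum_{l\ne0}\frac{(-1)^l}{(k'-k)\kappa+2\pi l}.
\]
\item[\rm(b)] In both cases $\|T\|\le1+o(1)$, $S\lt P^0$, and $\chi_IK\chi_I-S\lt_1\chi_IP\chi_I-P^0$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By Poisson summation, the kernel of $T^*bT-T_c^*bT_c$ is
\[
\sum_{l\ne0}\frac1{2\pi}\int b(x)\varphi_n'(x)\,e^{\ii n((k'-k)s(x)+2\pi lx)}\dif x .
\]
The phases have no stationary point, since $|k'-k|\kappa\le2\kappa<2\pi$. Integrate by parts $M$ times on each side of $x_0$. Since $s(x_0)=0$ and $e^{2\pi\ii lnx_0}=(-1)^l$, the first boundary terms sum to $[b]\Theta_{s'(x_0)}$. The other boundary terms are $O(n^{-1}l^{-2})$, together with all their derivatives in $k,k'$. A derivative of order $j$ of the remainder is $O(n^{1+j-M}|l|^{-M})$. So the error tends to zero in $C^\infty([-1,1]^2)$, hence in trace norm.

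(b) The norm bound is clear in the continuous case. In the lattice case, apply (a) on a larger interval to a smooth $b$ with $\chi_I\le b\le1$.

As $S$ and $P^0$ are self-adjoint, it suffices to test $S$ on smooth $\psi$ supported inside $I$. In the continuous case, $S$ is the compressed projection onto the frequencies $[-n,n]$ in the variable $s$. On $e^{\ii ns}\psi_+$ it keeps the frequencies $[-2n,0]$ of $\psi_+$, and on $e^{-\ii ns}\psi_-$ it keeps $[0,2n]$. Thus $SJ\psi-JP^0\psi\to0$ uniformly on $I$. In the lattice case we may replace cell averages by point values. The argument of (a) then shows that the sum defining $T^*J\psi$ differs from the integral by $O(n^{-M})$ for every $M$, so the same conclusion holds.

Finally, the coefficients of $e^{\ii a\varphi_n(x)-\ii b\varphi_n(y)}$ in $K_n^0$ and in $S$ have the same pole $a\delta_{ab}/(2\pi\ii(x-y))$. Hence Lemma \ref{rules}(e) applies to $K_n^0-S$, and (H2) gives the last claim.
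\end{proof}

\subsection{Commutators}
A smooth function $g$ on $X$ is \emph{admissible} if it has $\Gamma$-bounded support and $g'$ has compact support in $L$. Then $g\circ\pr$, which we also call $g$, has compact support in $\Gamma$ and is constant near each vertex. Convergence $g_n\to g$ of admissible functions means convergence in $C^\infty$, with the supports of $g_n$ and $g_n'$ inside fixed sets of these two kinds. Put $D=\bigoplus_jK_{jj}$ and $P_d=\bigoplus_jP_{jj}$.

\begin{lemma}\label{comm}
We have $D\lt P_d$. If $g_n\to g$, then $[D,g_n]\lt_2[P_d,g]$, and $\chi_I[D,g_n]\chi_I$ is $1$-convergent for every compact interval $I\subset L$. The operators $[P_d,g]$ and $\chi_EP_{ij}\chi_E$, for $i\ne j$ and $\Gamma$-bounded $E$, are trace class.
\end{lemma}
\begin{proof}
Let $I'\subset L$ be a compact interval containing $I$ in its interior. Lemma \ref{sine} gives the limit of $\chi_{I'}D\chi_{I'}$. By (H3), $(1-\chi_{I'})D\chi_I$ and $\chi_ID(1-\chi_{I'})$ are $2$-convergent. Vectors supported in such $I$ span a dense subspace and $D$ is uniformly bounded, so $D\lt P_d$.

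Lemma \ref{rules}(e) applies to $[S,g_n]$. With Lemma \ref{sine}(b), this shows that $\chi_I[D,g_n]\chi_I$ is $1$-convergent.

Next, cover the supports of the $g_n'$ by the interiors of finitely many disjoint compact subintervals of $L$. From each of them cut off two short end pieces on which $g_n$ is constant. Together with the complementary intervals, this partitions each slice. Consider the block of $[D,g_n]$ between two pieces $A,B$.
\begin{itemize}
\item If they lie in the same compact subinterval, the block is $1$-convergent.
\item For the other equal or adjacent pairs, $g_n$ is constant on $A\cup B$ and the block vanishes. It also vanishes if neither piece is $\Gamma$-bounded, since then $g_n=0$ on both.
\item For all remaining pairs, (H3) applies.
\end{itemize}

For the last claim, let $\Gamma',\Gamma''$ be disjoint closed subsets of $\Gamma$ with $\Gamma'$ compact. On $\Gamma'\times\Gamma''$ we have $\frac1{w-z}=\frac1{2\pi\ii}\oint\frac{\dif\zeta}{(\zeta-z)(w-\zeta)}$ for a cycle separating them. This is an integral of rank one operators, so it is trace class. It covers $\chi_EP_{ij}\chi_E$ and the blocks of the third kind above.
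\end{proof}

\section{Asymptotic analysis for smooth test functions}\label{smooth}
Fix a $\Gamma$-bounded set $E$ containing the supports of all the functions considered. Replace each off-diagonal block $K_{ij}$ by $\chi_EK_{ij}\chi_E$, and do the same for $P$. This does not change any moment. Now
\[
K=D+O,\qquad P=P_d+P_o,\qquad O\lt_2P_o,
\]
where $O$ has zero diagonal blocks. When the inverse exists, define the tilted kernel
\[
K^g=e^gK(1+\sigma_gK)^{-1},
\]
and define $P^g$ in the same way. Write $P_E=\chi_EP\chi_E$. The operator $1+\sigma_gP$ is triangular with respect to $E$ and its complement. So it is invertible if and only if $1+\sigma_gP_E$ is, and then $\chi_EP^g\chi_E=(P_E)^g$. Finally, put
\[
\Phi_n(f)=\E\,e^{\cN(f)-\E\cN(f)},\qquad Q(g)=\iint g'(x)g'(y)\,\cG(x,y)\dif x\dif y.
\]

\subsection{The limiting operator}
\begin{lemma}\label{cauchy}
Let $g$ be admissible and $t\in\R$. Then $1+\sigma_{tg}P$ is invertible, and
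\[
\tr\big(g(P^{tg}-P)\chi_E\big)=t\,\widetilde Q(g),\qquad\text{where}\quad\widetilde Q(g)=-\frac1{2\pi\ii}\int_\Gamma(\cC_+g)\dif g.
\]
If $g$ is real, then $\re\widetilde Q(g)=Q(g)$.
\end{lemma}
\begin{proof}
The contour has no endpoints and $g$ is constant near the vertices, so $\cC g$ is bounded. Put $h=\cC_-g$. Let $\psi$ be smooth and supported in $\pr^{-1}(E)$, away from its endpoints and the vertices. The product $\cC g\cdot\cC\psi$ is bounded, vanishes at infinity, and has the jump $g\,\cC_+\psi+h\psi$. By Liouville's theorem it is the Cauchy transform of this jump. Taking boundary values gives $(g+h)P_E=P_EgP_E+P_Eh$, that is,
\begin{equation}\label{star}
[P_E,h]=(1-P_E)gP_E.
\end{equation}
The right side is trace class by Lemma \ref{comm}, since $(1-P_d)gP_d=[g,P_d]P_d$.

Let $P_t=e^{-th}P_Ee^{th}$. By \eqref{star}, $\partial_tP_t=(1-P_t)gP_t$. Let $V_t$ be the invertible solution of $\partial_tV_t=gP_tV_t$ with $V_0=1$. Then $\partial_t(P_tV_t)=gP_tV_t$, so $P_tV_t=e^{tg}P_E$. It follows that $V_t=1+\sigma_{tg}P_E$. Hence this operator is invertible, and $(P_E)^{tg}=P_t$.

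By cyclicity, $\tr(g\,\partial_tP_t)=\tr(g[P_E,h])$ does not depend on $t$. The kernel of $[P_E,h]$ is $\frac{h(w)-h(z)}{2\pi\ii(w-z)}\dif w$. It is continuous near the diagonal away from the vertices, so by \cite{Bri} the trace is $\frac1{2\pi\ii}\int_\Gamma gh'\dif z$. Integration by parts gives $h'=\cC_-(g')$, where $g'=\dif g/\dif z$. The duality $\int g\,\cC_-(g')\dif z=-\int g'\,\cC_+g\dif z$ now yields $\widetilde Q(g)$.

For real $g$, another integration by parts gives $\im\cC g(z)=\frac1{2\pi}\int_\Gamma\log|w-z|\dif g(w)$. Therefore
\[
\re\widetilde Q(g)=-\frac1{4\pi^2}\int_\Gamma\int_\Gamma\log|z-w|\dif g(z)\dif g(w).
\]
With the chosen orientations this is $Q(g)$.
\end{proof}

\subsection{The tilted kernel}
\begin{proposition}\label{tilt}
Let $g_n\to g$ be admissible. Then $1+\sigma_{g_n}K$ is invertible for large $n$, and:
\begin{itemize}
\item[\rm(a)] $K^{g_n}-K\lt_2P^g-P$, and $\chi_I(K^{g_n}-K)\chi_I$ is $1$-convergent for every compact interval $I\subset L$;
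\item[\rm(b)] $\Phi_n(g_n)\to e^{Q(g)/2}$.
\end{itemize}
\end{proposition}
\begin{proof}
We drop the index from $g_n$, and write $\sigma=\sigma_g$ and $\tilde\sigma=\sigma_{-g}$. Since $\sigma+\tilde\sigma+\sigma\tilde\sigma=0$ and $D^2=D$,
\[
(1+\sigma K)(1+\tilde\sigma D)=1-\sigma[\tilde\sigma,D]D+\sigma O(1+\tilde\sigma D).
\]
This is $1$ plus a $2$-convergent sequence, and so is the product in the other order. The limits are invertible, by Lemma \ref{cauchy} applied to $P$ and to each $P_{jj}$. By Lemma \ref{rules}(d), $1+\sigma K$ is invertible for large $n$, and $(1+\sigma K)^{-1}-(1+\tilde\sigma D)$ is $2$-convergent.

Put $Z=(1-D)\sigma D=[\sigma,D]D$. It is $2$-convergent and satisfies $Z=(1-D)ZD$. We have
\begin{gather*}
K^g-K=(1-K)\sigma K(1+\sigma K)^{-1},\\
(1-K)\sigma K=Z+\big((1-D)\sigma O-O\sigma D\big)-O\sigma O,\qquad
Z(1+\tilde\sigma D)=Ze^{-g}+Z[\tilde\sigma,D].
\end{gather*}
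Combining these identities gives
\begin{equation}\label{dec}
K^g-K=Ze^{-g}+O'+Y,
\end{equation}
where $O'$ is $2$-convergent with zero diagonal blocks and $Y$ is $1$-convergent. All the limits are the corresponding expressions in $P$.

For $I'$ slightly larger than $I$,
\[
\chi_IZ\chi_I=\big(\chi_I[\sigma,D]\chi_{I'}\big)D\chi_I+\big(\chi_I[\sigma,D]\big)\big((1-\chi_{I'})D\chi_I\big).
\]
The first term is $1$-convergent by Lemma \ref{comm}. The second is a product of two $2$-convergent sequences. This proves (a).

For (b), put $w=ge^{-g}$. The operator $\chi_EZ\chi_E$ is trace class by (H1). Recall that $\tr AB=\tr BA$ whenever both products are trace class \cite[Corollary 3.8]{Sim}. With $A=w(1-D)$ and $B=Z\chi_E$ this gives
\[
\tr(wZ\chi_E)=\tr\big(Z\,D[D,w]\big).
\]
The right side is the trace of a product of two $2$-convergent sequences, so it converges. The term $O'$ in \eqref{dec} does not contribute to the trace. The same identities hold for $P$, where the operators $Z,O',Y$ are all trace class. Hence
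\[
\tr\big(g(K^g-K)\chi_E\big)\to\tr\big(g(P^g-P)\chi_E\big).
\]
The same argument applies with the tilt $t_ng$ whenever $t_n\to t$, keeping the factor $g$ in front. So, uniformly for $t\in[0,1]$,
\[
\partial_t\log\Phi_n(tg)=\tr\big(g(K^{tg}-K)\chi_E\big)\to t\,\widetilde Q(g).
\]
Thus $\log\Phi_n(g)\to\widetilde Q(g)/2$. For real $g$ the left side is real, so $\widetilde Q(g)=Q(g)$. Both are quadratic forms, so they agree for complex $g$ as well.
\end{proof}

\section{Proofs of the main results}\label{proofs}
\subsection{Proof of Theorem \ref{main}}
To obtain uniformity, we allow the points $x_j$ and the values of $f$ to depend on $n$ and converge. In the lattice case we may move each $x_j$ to $n^{-1}(\Z+\frac12)$ without changing $\cN(f)$.

Choose disjoint compact intervals $I_j\subset L$ around the $x_j$. Let $s_j,T_j,S_j,P_j^0$ be the objects of Lemma \ref{sine} for $(I_j,x_j)$. Put $I=\bigcup I_j$, $S=\bigoplus S_j$ and $P^0=\bigoplus P_j^0$.

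Fix an odd real function $\rho$, smooth off $0$ and supported in $[-\varepsilon,\varepsilon]$, with $|\rho|\le\frac12$ and $\rho=\frac12$ on $(0,\varepsilon/2]$. For small $\varepsilon$,
\[
f_1=\sum_ju_j\,\rho(s_j)\chi_{I_j},\qquad g=f-f_1
\]
define a convergent sequence of admissible functions $g$.

\paragraph{Separation of the jumps.} Write $\sigma=\sigma_{f_1}$. Since $|\im f_1|\le\frac12\max_j|\im u_j|<\frac\pi2$, we have $\re e^{f_1}\ge c$ for some $c\in(0,1)$. By Lemma \ref{sine}(b),
\begin{equation}\label{accretive}
\re(1+T_j^*\sigma T_j)\ge1-(1-c)\|T_j\|^2\ge c-o(1).
\end{equation}
Hence $1+\sigma S$ has a uniformly bounded inverse. By Lemma \ref{rules}(c),
\[
B_n=(1+\sigma S)^{-1}\sigma\ \lt\ B=(1+\sigma P^0)^{-1}\sigma .
\]
These operators are block diagonal with respect to the $I_j$.

Let $R_n=\chi_IK^g\chi_I-S$. By Lemma \ref{sine}, (H3) and Proposition \ref{tilt}, $R_n\lt_2R=\chi_IP^g\chi_I-P^0$, and the diagonal blocks $R_{n,jj}$ are $1$-convergent. The identity $1+\sigma_fK=(1+\sigma K^g)(1+\sigma_gK)$ gives
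\[
\Phi_n(f)=\Phi_n(g)\,\det(1+B_nR_n)\,e^{-\tr f_1(\chi_IK\chi_I-S)}\prod_jZ_{n,j},\qquad
Z_{n,j}=\det(1+\sigma S_j)\,e^{-\tr f_1S_j}.
\]
Only the diagonal blocks contribute to $\tr B_nR_n$ and to the trace in the exponent. Lemma \ref{rules} and Proposition \ref{tilt}(b) therefore give
\begin{equation}\label{ratio}
\frac{\Phi_n(f)}{\prod_jZ_{n,j}}\to\mathcal D(\rho):=e^{Q(g)/2}\,{\det}_2(1+BR)\exp\sum_j\tr\big(B_jR_{jj}-f_1(\chi_{I_j}P\chi_{I_j}-P_j^0)\big).
\end{equation}

\paragraph{The limit is Gaussian.} Let $\eta_\delta\ge0$ be an even mollifier supported in $[-\delta,\delta]$, with $\delta<\varepsilon/2$. Put $\rho_\delta=\rho-\frac12\sgn+\frac12\eta_\delta*\sgn$. Keep $g$ fixed, and replace $\rho$ by $\rho_\delta$ in $f_1$. The derivation of \eqref{ratio} is unchanged, but now $f_\delta=g+f_1$ is admissible.

We may therefore apply Proposition \ref{tilt}(b) to the numerator. We may also apply it to each $Z_{n,j}$, after using Lemma \ref{sine}(a) with $[b]=0$ in the lattice case. Indeed, the sine kernel is of Cauchy type, with $K_n=K_n^0$ and $\Omega_\pm(s)=s$ in two copies of $\C$. We get
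\[
\mathcal D(\rho_\delta)=\exp\frac12\Big(Q(f_\delta)-\sum_ju_j^2Q_0(\rho_\delta)\Big),\qquad
Q_0(\rho_\delta)=-\frac1{2\pi^2}\iint\rho_\delta'(s)\rho_\delta'(s')\log|s-s'|\dif s\dif s'.
\]

Let $\delta\to0$. The bound \eqref{accretive} is uniform in $\delta$, so the operators $B$ and their adjoints converge strongly. As $R$ does not depend on $\delta$, we obtain $\mathcal D(\rho_\delta)\to\mathcal D(\rho)$.

On the other hand, $\dif f_\delta=u_j\eta_\delta(s_j)\dif s_j$ on $I_j$, and $\dif f_\delta=0$ elsewhere. Put $q_\delta=-\frac1{2\pi^2}\iint\eta_\delta(s)\eta_\delta(s')\log|s-s'|\dif s\dif s'$. Then $Q_0(\rho_\delta)=q_\delta+c_\rho+o(1)$ for a constant $c_\rho$, and
\[
Q(f_\delta)=\sum_{j\ne k}u_ju_k\cG(x_j,x_k)+\sum_ju_j^2\Big(q_\delta+\frac{\log\kappa(x_j)}{2\pi^2}+\cG^{\rm reg}(x_j)\Big)+o(1).
\]
The divergent terms cancel, and
\begin{equation}\label{gauss}
\mathcal D(\rho)=\exp\Big(\sum_{j<k}u_ju_k\cG(x_j,x_k)+\frac12\sum_ju_j^2\Big(\frac{\log\kappa(x_j)}{2\pi^2}+\cG^{\rm reg}(x_j)-c_\rho\Big)\Big).
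\end{equation}

\paragraph{The local factor.} In the continuous case $Z_{n,j}=Z_n(u_j)$, where $Z_n(u)$ is the centred exponential moment of $\cN(u\rho)$ for the sine kernel $\frac{\sin n(s-s')}{\pi(s-s')}$. It is analytic and, by \eqref{accretive}, nonzero for $|\im u|<\pi$.

In the lattice case, $1+T_c^*\sigma T_c$ is the compression to $[-1,1]$ of the Fourier multiplier $e^{u\rho(\cdot/n)}$, with $u=u_j$. It converges strongly to the compression $W(u)$ of $e^{(u/2)\sgn}$, and the inverses are uniformly bounded. Lemma \ref{sine}(a) and $\tr\Theta_\kappa=0$ give
\begin{equation}\label{latt}
\frac{Z_{n,j}}{Z_n(u_j)}\to c\big(u_j,\kappa(x_j)\big),\qquad c(u,\kappa)=\det\big(1+2\sinh(u/2)\,\Theta_\kappa W(u)^{-1}\big).
\end{equation}
Note that $c(u,\kappa)\to1$ as $\kappa\to0$, locally uniformly in $u$.

To find $Z_n$ and $c$, consider the discrete sine process on $n^{-1}\Z$, with kernel $\frac{\sin n\kappa(x-y)}{\pi(x-y)}$ and constant $\kappa\in(0,\pi)$. It is of Cauchy type, with $K_n=K_n^0$ and $\cG=-\frac1{2\pi^2}\log|x-y|$. Take $f=u\chi_{(0,\ell)}$ with $\kappa\ell>2\varepsilon$. Then $\E e^{\cN(f)}$ is the Toeplitz determinant of size $N\sim n\ell$ with symbol $\exp(u\chi_{[-\kappa,\kappa]})$. By the Fisher--Hartwig theorem \cite{Bas,Ehr,DIK} it equals
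\[
e^{uN\kappa/\pi}\,(2N\sin\kappa)^{u^2/(2\pi^2)}\,\mathsf G(u)^2\,(1+o(1)),
\]
locally uniformly for $|\im u|<\pi$.

By reflection, the two local factors in \eqref{ratio} are equal. Compare with \eqref{gauss}, and take the square root that equals $1$ at $u=0$. Each local factor is then
\[
\Big(\frac{2n\sin\kappa}\kappa\Big)^{u^2/(4\pi^2)}e^{c_\rho u^2/2}\,\mathsf G(u)\,(1+o(1)).
\]
By \eqref{latt}, for all small $\kappa$,
\[
\frac{Z_n(u)}{(2n)^{u^2/(4\pi^2)}e^{c_\rho u^2/2}\,\mathsf G(u)}\to\frac{(\sin\kappa/\kappa)^{u^2/(4\pi^2)}}{c(u,\kappa)}.
\]
The left side does not involve $\kappa$, so letting $\kappa\to0$ shows that the limit is $1$. Consequently $c(u,\kappa)=(\sin\kappa/\kappa)^{u^2/(4\pi^2)}$ for every $\kappa\in(0,\pi)$. In both the continuous and the lattice case we have proved
\[
Z_{n,j}\sim\big(2n\hat\kappa(x_j)/\kappa(x_j)\big)^{u_j^2/(4\pi^2)}e^{c_\rho u_j^2/2}\,\mathsf G(u_j).
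\]
Inserting this and \eqref{gauss} into \eqref{ratio} gives \eqref{mainf}. \qed

\subsection{Proof of Theorem \ref{integrable}}
We use the following criterion here and for the Aztec diamond.

\begin{lemma}\label{crit}
Suppose that on $I\times I$,
\[
(x-y)K_n(x,y)=\sum_{a,b}e^{\ii a\varphi_n(x)-\ii b\varphi_n(y)}A_{n,ab}(x,y),
\]
where $A_{n,ab}\to(x-y)P_{ab}$ in $C^\infty$ and $A_{n,ab}(x,x)=a\delta_{ab}/(2\pi\ii)$. Then {\rm(H2)} holds on $I$.
\end{lemma}
\begin{proof}
The function $A_{n,ab}-(x-y)P_{ab}$ vanishes on the diagonal. Its quotient by $x-y$ therefore tends to zero in $C^\infty$. Apply Lemma \ref{rules}(e).
\end{proof}

\paragraph{The general statement.} Let $d_k$ be the entries of $\mathsf D$. For $|x|\ge1$, the $k$-th components of $F$ and $H$ are $O(|x|^{d_k})$ and $O(|x|^{-d_k})$. Since $|d_k|<\frac12$, the Hilbert transform is bounded on $L^2(|x|^{2d_k}\dif x)$ \cite{BK}. So the part of $K$ with $|x|,|y|\ge1$ is bounded. The rest is Hilbert--Schmidt. Thus $K$ is a bounded idempotent, and so are its dilations. This gives (H1).

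The rescaled kernel is $(r^{-\mathsf D}F(rx))^{\rm T}(r^{\mathsf D}H(ry))/(x-y)$. Lemma \ref{crit}, (I2) and (I3) give (H2).

For (H3), let $w(x)=(1+|x|)^{-1}$ on $L$ and $w=1$ off $L$. Then $|x-y|^{-1}\le Cw(x)w(y)$ on $A\times B$. It suffices to show that $r^{-\mathsf D}F(r\cdot)$ and $r^{\mathsf D}H(r\cdot)$ differ from their leading terms by $o(1)$ in $L^2(w^2\dif x)$. On $\{x\in L:|x|\ge1/r\}$ this follows by dominated convergence. On the complement, the squared norms of the components are $O(r^{\mp2d_k-1})$, which tends to zero.

\paragraph{The Airy kernel.} The reflected kernel is an orthogonal projection, with $F=(\Ai(-x),\Ai'(-x))$ and $H=(-\Ai'(-x),\Ai(-x))$. Split $\Ai(-x)=\sum_\pm e^{\pm\pi\ii/3}\Ai(xe^{\pm\pi\ii/3})$. The two summands have a constant Wronskian. Their classical expansions give (I2), with $\varphi=\frac23x^{3/2}-\frac\pi4$, $\mathsf D=\diag(-\frac14,\frac14)$, and limits $F_a=(1,-\ii a)/\sqrt{4\pi}$ and $H_b=(-\ii b,1)/\sqrt{4\pi}$. Hence
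\begin{equation}\label{Pairy}
P_{ab}(x,y)=\frac{(xy)^{-1/4}}{4\pi(\Omega_a(x)-\Omega_b(y))},\qquad\Omega_a(x)=\ii a\sqrt x,
\end{equation}
which is \eqref{Pab} with $m_a=x^{-1/4}$.

\paragraph{The tacnode kernel.} We use the solution $M$ of the $4\times4$ RH problem of \cite{DKZ}, in the six-ray form of \cite[Section 2.1]{Xu}. At infinity,
\[
M=(I+O(z^{-1}))\diag\big((-z)^{-\frac14},z^{-\frac14},(-z)^{\frac14},z^{\frac14}\big)\,A\,\diag\big(e^{-\theta_1+\tau z},e^{-\theta_2-\tau z},e^{\theta_1+\tau z},e^{\theta_2-\tau z}\big).
\]
Here $\theta_1=\frac23\mathrm r_1(-z)^{3/2}+2\mathrm s_1(-z)^{1/2}$ and $\theta_2=\frac23\mathrm r_2z^{3/2}+2\mathrm s_2z^{1/2}$. The matrix $A$ acts as $\frac1{\sqrt2}\left(\begin{smallmatrix}1&-\ii\\-\ii&1\end{smallmatrix}\right)$ on the coordinates $1,3$, and as its complex conjugate on the coordinates $2,4$.

Let $e=e_1+e_2$, $h=e_3+e_4$ and $N=eh^{\rm T}$, and let $E_{jk}$ be the matrix units. There is an entire invertible matrix $\widehat M$ which equals $MJ_1$, $M$, $MJ_2$ in the three upper sectors, listed from right to left. In the three lower sectors, $\widehat M(I-N)$ equals $MJ_5^{-1}$, $M$, $MJ_4^{-1}$. The jump matrices are
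\begin{align*}
J_1&=I-E_{21}+E_{31}+E_{34},&J_2&=I-E_{12}+E_{42}+E_{43},\\
J_5&=I+E_{21}+E_{31}-E_{34},&J_4&=I+E_{12}+E_{42}-E_{43}.
\end{align*}
The kernel is given by $F=\widehat Me$ and $H=\widehat M^{-\rm T}h/(2\pi\ii)$. It is smooth, hence locally trace class.

To prove the reproducing property, let $\Pi_0=E_{11}+E_{22}$. Put $\Pi=\widehat M\Pi_0\widehat M^{-1}$ in the upper half-plane, and put
\[
\Pi=\widehat M(I-N)\Pi_0(I+N)\widehat M^{-1}=\widehat M(\Pi_0+N)\widehat M^{-1}
\]
in the lower half-plane. Then $\Pi_--\Pi_+=2\pi\ii FH^{\rm T}$ on $\R$.

In the two middle sectors $M^{-1}\Pi M=\Pi_0$. In the right sectors it equals $\Pi_0\pm E_{31}$, and $e^{2\theta_1}$ is bounded there. In the left sectors it equals $\Pi_0\pm E_{42}$, and $e^{2\theta_2}$ is bounded there. Hence $\Pi(z)=O(|z|^{1/2})$. For distinct $x,w$ in the upper half-plane, closing the contours gives
\[
\int_\R K(x,y)K(y,w)\dif y=H(w)^{\rm T}\,\frac{\Pi(x)-\Pi(w)}{x-w}\,F(x)=K(x,w),
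\]
because $\Pi F=F$ and $H^{\rm T}\Pi=0$ there. Both sides are entire in $x$ and $w$, so (I1) holds.

For $x>0$ we have $F=M_+(e_1+e_3)$ and $H=M_+^{-\rm T}(e_3-e_1)/(2\pi\ii)$. Also $\theta_{1,+}=\ii\varphi$, with $\varphi=\frac23\mathrm r_1x^{3/2}-2\mathrm s_1x^{1/2}$. For $x<0$ the same formulas hold with $e_2,e_4,\theta_2$ in place of $e_1,e_3,\theta_1$.

Conjugate the kernel by $e^{\tau|x|}$. Then (I2) holds with $\mathsf D=\frac14\diag(-1,-1,1,1)$. The pairing condition is just $M^{-1}M=I$. The expansions may be differentiated, since the factor $I+O(z^{-1})$ is analytic across the real axis.

The limiting vectors at $+\infty$ and at $-\infty$ occupy complementary coordinates, so the limiting kernel vanishes for $xy<0$. For $x,y>0$, multiplying out the $2\times2$ block gives \eqref{Pairy}, with the constant ratio $m_+/m_-=-\ii$. The negative half-line gives its mirror image. This proves (I3). \qed

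\subsection{Proof of Theorem \ref{multi}}
In each case there is one slice for each distinct $t_j$. We verify (H1)--(H3); the formulas then follow from Theorem \ref{main} and \eqref{half}.

\paragraph{(a) The Airy line ensemble.} Use the coordinate $x=-\xi/r$, and put $n=r^{3/2}$. The diagonal blocks are covered by Theorem \ref{integrable}. For $t>t'$ the rescaled block is
\[
\int_0^\infty e^{-\nu(t-t')}\Psi_\nu(x)\Psi_\nu(y)\dif\nu,\qquad\Psi_\nu(x)=r^{1/4}\Ai(\nu r^{-1/2}-rx),
\]
and for $t<t'$ the integral is $-\int_{-\infty}^0$.

Since $\int_{-y}^\infty\Ai^2\le C(1+y_+)^{1/2}$, we have $\int_{-\infty}^b\Psi_\nu^2\le C(b+r^{-1}+|\nu|r^{-3/2})^{1/2}$ for $b>0$. Together with the expansion of $\Ai$, this shows that $\Psi_\nu-Je_\nu\to0$ in $L^2(-\infty,b)$, where
\[
e_{\nu,a}(x)=(4\pi)^{-1/2}x^{-1/4}e^{-\ii a\nu\sqrt x}.
\]
The same bound gives domination in $\nu$. So the block is $1$-convergent on $\Gamma$-bounded sets. Integrating in $\nu$, its limit is \eqref{Pairy} with $\Omega_a=t+\ii a\sqrt x$. The contours $\Gamma_j$ are parallel lines and $\kappa=\sqrt x$, which proves (a).

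\paragraph{(b) The tacnode process.} Let $\alpha=\tau$ and $\alpha'=-\tau'$. Each of $\alpha$, $\alpha'$ and $\alpha+\alpha'$ is either $0$ or of order $\sqrt r$. Shifting $w$ in \eqref{Bdef} gives
\begin{gather*}
B^\iota_\alpha(\xi,\nu)=e^{\gamma_\iota}\,e^{-c_0\omega_\iota\alpha\nu}\,U^\iota_\alpha(\xi,\nu),\qquad\gamma_\iota=\iota\omega_\iota\alpha\xi-\omega_\iota^2\big(\Sigma\alpha+\tfrac23\alpha^3\big),\\
U^\iota_\alpha(\xi,\nu)=c_0^{1/2}\omega_\iota^{1/3}\Ai\big(\omega_\iota^{1/3}(c_0\nu-\iota\xi+\omega_\iota(\Sigma+\alpha^2))\big).
\end{gather*}
The kernel $U_\alpha^\iota$ defines a unitary operator on $L^2(\R)$.

We need two identities. First, for $\alpha+\alpha'<0$ the heat kernel in \eqref{tac} equals $\int_\R B^\iota_\alpha(\xi,\nu)B^\iota_{\alpha'}(\xi',\nu)\dif\nu$ for either $\iota$, by Fourier inversion. Second,
\begin{equation}\label{conv}
\int_\R\Ai(\nu+\nu'+\sigma_0)B^\iota_\alpha(\xi,\nu')\dif\nu'=B^{-\iota}_\alpha(\xi,\nu)\qquad(\alpha<0).
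\end{equation}
To see this, take $\omega_\iota\alpha<\re w<0$ in \eqref{Bdef}, use $\int\Ai(y)e^{qy}\dif y=e^{q^3/3}$ for $\re q>0$, and change $w$ to $-w$.

We have $\gamma_+-\gamma_-=(\omega_++\omega_-)\alpha(\xi-\xi_0)$, where $\xi_0=(\omega_+-\omega_-)(\Sigma+\frac23\alpha^2)$. Call $\{\iota(\xi-\xi_0)>0\}$ \emph{side $\iota$}, with indicator $\chi_\iota$. On side $\iota$, divide both $B^+_\alpha$ and $B^-_\alpha$ by $e^{\gamma_\iota}$. Since $\gamma_\iota$ is odd in $\alpha$, this amounts to a conjugation of the kernel, and we use it from now on.

On side $-\iota$, the function $B_\alpha^\iota$ now carries the factor $e^{-(\omega_++\omega_-)\alpha|\xi-\xi_0|}$, which is at most $1$ for $\alpha\ge0$. There the argument of the Airy function in $U_\alpha^\iota$ is at least $\omega_\iota^{1/3}(c_0\nu+|\xi-\xi_0|+c\alpha^2-C)$, with $c>0$. Hence
\begin{equation}\label{mass}
\mathfrak m_\alpha(\nu):=\max_\iota\int\chi_{-\iota}\,U^\iota_\alpha(\xi,\nu)^2\dif\xi\le
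\begin{cases}Ce^{-c(\nu+\alpha^2)},&\nu\ge0,\\ C(1+|\nu|)^{1/2},&\nu<0.\end{cases}
\end{equation}

For $\xi$ on side $\iota$ and $\nu>0$, put $\mathsf d^\iota_\alpha=B^{-\iota}_\alpha-\sA B^\iota_\alpha$. We claim that
\begin{equation}\label{small}
\|\mathsf d_0^\iota\|_2<\infty,\qquad\|\mathsf d^\iota_\alpha\|_2\to0\quad\text{as }|\alpha|\to\infty.
\end{equation}
For $\alpha\ge0$, the first term is controlled by \eqref{mass}. By unitarity, the second has squared norm at most $\iint_{\nu,\nu'>0}\Ai(\nu+\nu'+\sigma_0)^2e^{-2c_0\omega_\iota\alpha\nu'}$. For $\alpha<0$, \eqref{conv} expresses $\mathsf d_\alpha^\iota$ as an integral over $\nu'<0$. Its squared norm is then at most $C\int_0^\infty(1+y)^{1/2}e^{-2c_0\omega_\iota|\alpha|y}\dif y$. This proves \eqref{small}.

Let $K^\iota$ be $\langle B^\iota_\alpha,B^\iota_{\alpha'}\rangle$ minus the heat kernel term. On side $\iota$, it is the extended Airy kernel in the variables $\omega_\iota^{2/3}\tau$ and $\omega_\iota^{1/3}(\omega_\iota(\Sigma+\tau^2)-\iota\xi)$. Write
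\[
K=\sum_\iota\chi_\iota K^\iota\chi_\iota+\mathcal E.
\]
We show that $\|\mathcal E\|_2\to0$ for each block, except when $\alpha=\alpha'=0$. In that case $\mathcal E$ is a fixed Hilbert--Schmidt operator.

If both points are on side $\iota$, block elimination in \eqref{tac} gives
\begin{equation}\label{same}
\mathcal E=\big\langle\mathsf d^\iota_\alpha,(1-\sA^2)^{-1}\mathsf d^\iota_{\alpha'}\big\rangle.
\end{equation}
By \eqref{small}, the claim holds here even in trace norm.

Now let $\xi$ be on side $+$ and $\xi'$ on side $-$; the opposite case is symmetric. Substitute $B^-_{\alpha'}-\sA B^+_{\alpha'}=(1-\sA^2)B^-_{\alpha'}-\sA\mathsf d^-_{\alpha'}$ in the same elimination formula. This gives
\[
K=V-\big\langle\mathsf d^+_\alpha,\sA(1-\sA^2)^{-1}\mathsf d^-_{\alpha'}\big\rangle,\qquad
V=K^-+\langle B^+_\alpha,\mathsf d^-_{\alpha'}\rangle=K^++\langle\mathsf d^+_\alpha,B^-_{\alpha'}\rangle .
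\]
The second term of $K$ is controlled by \eqref{small}. For $V$ there are three cases.
\begin{itemize}
\item Let $\alpha\ge0$. Then $\|\langle B^+_\alpha,\mathsf d^-_{\alpha'}\rangle\|_2\le\|e^{-c_0\omega_+\alpha\nu}\mathsf d^-_{\alpha'}\|_2$. Also $\|K^-\|_2^2\le\int e^{-2c_0\omega_-|\alpha+\alpha'||\nu|}\mathfrak m_\alpha(\nu)\dif\nu$, over $\nu>0$ if $\alpha+\alpha'\ge0$ and over $\nu<0$ otherwise. By \eqref{mass} and \eqref{small}, both bounds are finite, and they tend to zero unless $\alpha=\alpha'=0$.
\item Let $\alpha'\ge0$. Use the second expression for $V$ in the same way.
\item Let $\alpha,\alpha'<0$. By \eqref{conv} and the heat kernel identity,
\[
V=-\iint_{\nu,\nu'<0}B^+_\alpha(\xi,\nu)\Ai(\nu+\nu'+\sigma_0)B^-_{\alpha'}(\xi',\nu')\dif\nu\dif\nu'.
\]
By unitarity, $\|V\|_2^2\le C/|\alpha\alpha'|\to0$.
\end{itemize}

It follows that the diagonal blocks are uniformly bounded. They are idempotent, because the reproducing property proved above is invariant under conjugation. The kernel \eqref{tac} is smooth, so it is trace class on bounded sets. Thus (H1) holds.

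In the coordinate $x=\xi/r$, the liquid region is $\{\iota x>\omega_\iota t^2\}$, $\iota=\pm$, and its part $\iota$ lies on side $\iota$. By (a), the sum $\sum\chi_\iota K^\iota\chi_\iota$ satisfies (H2) and (H3), with the two sides mapped to different copies of $\C$. The term containing $\Sigma$ is a translation by $O(1/r)$, which is absorbed in $\varphi_n$.

The remainder $\mathcal E$ affects neither condition. Only the block with $t=t'=0$ needs comment. In (H3), one of $A,B$ is at a positive distance from $0$, so the Hilbert--Schmidt norm of the fixed operator $\mathcal E$ on $rA\times rB$ tends to zero. In (H2), both factors in \eqref{same} tend to zero when restricted to $rI$.

Finally, in the Airy variables of side $\iota$, the point $z_j$ of part (a) is $\omega_\iota^{2/3}z_j^\iota$. This gives the stated values of $z_j^\pm$ and $\Lambda_j^\pm$.

\paragraph{(c) The Aztec diamond.} Use $x=\xi/n$. The diagonal blocks are orthogonal projections and the state space is finite, so (H1) holds. Fix a slice $t$ and put $l=\lfloor nt\rfloor$.

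For real $\xi\in(0,n)$, write $c_k$ as a Cauchy integral over the unit circle. Let $c_k^+$ and $c_k^-$ be the contributions of the lower and upper halves, and define $p_k^\pm$ accordingly. They are complex conjugates. Integrating the derivative of $(1-z)^{\xi+1}(1+z)^{n-\xi+1}z^{-k-1}$ shows that both halves satisfy
\[
(k+1)c_{k+1}=(n-2\xi)c_k-(n-k+1)c_{k-1}.
\]
So $c_k^-c_{k-1}^+-c_{k-1}^-c_k^+$ is $\binom{n+1}k$ times its value at $k=0$. As $c_0=1$ and $c_{-1}=0$, that value is $-c_{-1}^-$. This is a beta integral, equal to $2^{n+1}/\big(2\pi\ii(n+1)\binom n\xi\big)$. With $\varrho_l=\frac12\sqrt{l(n+1-l)}$ we obtain
\begin{equation}\label{caso}
\varrho_l\big(p_{l-1}^+p_l^--p_l^+p_{l-1}^-\big)=\frac1{2\pi\ii},\qquad
\sum_{k<l}p_k(\xi)p_k(\xi')=\varrho_l\,\frac{p_{l-1}(\xi)p_l(\xi')-p_l(\xi)p_{l-1}(\xi')}{\xi-\xi'}.
\end{equation}
The second identity is the Christoffel--Darboux formula.

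Let $L=\{x:(1-2x)^2<4t(1-t)\}$. For $x\in L$, the action $\mathcal S(z)=x\log(1-z)+(1-x)\log(1+z)-t\log z$ has the critical points $Re^{\pm\ii\theta}$, where
\[
R=\sqrt{\frac t{1-t}},\qquad\cos\theta(x)=\frac{1-2x}{2\sqrt{t(1-t)}},\qquad0<\theta<\pi.
\]
Deform the lower half circle into the segment from $-1$ to $-R$, the lower half of $|z|=R$, and the segment from $R$ to $1$. On the arc, $\re\mathcal S$ is strictly concave in $\cos\arg z$, so it has a strict maximum at the critical point. On the segments it decreases from $\pm R$ to $\pm1$, since $\mathcal S'$ has no real zero.

The saddle point method therefore applies, uniformly for $x$ in a complex neighbourhood of any compact subinterval of $L$. Put $\varphi_n(x)=\arg p_l^+(nx)$. For each fixed $k$, we get in $C^\infty_{\rm loc}(L)$
\[
\frac{\varphi_n'}n\to\kappa=\arg\frac{1-Re^{-\ii\theta}}{1+Re^{-\ii\theta}}\in(0,\pi),\qquad
\frac{p^+_{l+k}}{p_l^+}\to e^{\ii k\theta},\qquad n|p_l^+|^2\to\frac{\theta'}{2\pi}.
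\]
The last limit follows from the previous one and \eqref{caso}.

Let $\Psi_k(x)=\sqrt n\,p_{l+k}(nx)$ and $e_{k,a}=(\theta'/2\pi)^{1/2}e^{\ii ak\theta}$. Then $\Psi_k-Je_k\to0$ locally uniformly in $L$. Both $\Psi_k\in H_n$ and $e_k\in\cH$ are unit vectors. So no mass is left outside compact subsets of $L$, and $\|\Psi_k-Je_k\|\to0$.

Conjugate \eqref{aztec} by $\binom nl^{1/2}$. The coefficient of the $k$-th term then tends to $(R'/R)^k$, where $R'$ belongs to the second slice. It is at most $(l/l')^{|k|/2}$ for $l<l'$, and at most $((n-l)/(n-l'))^{k/2}$ for $l>l'$. So the off-diagonal blocks are $1$-convergent. Summing the geometric series gives the limit
\[
P_{ab}(x,y)=-\frac{\sqrt{\theta'(x)\theta'(y)}}{2\pi}\,\frac{\Omega_a(x)}{\Omega_a(x)-\Omega_b(y)},\qquad\Omega_a=Re^{-\ii a\theta}.
\]
This is \eqref{Pab} with $m_a=\sqrt{\theta'}\,\Omega_a$. The contours $\Gamma_j$ are concentric circles.

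On a single slice, the Christoffel--Darboux formula has the same limit, because $y-x=\sqrt{t(1-t)}\,(\cos\theta(x)-\cos\theta(y))$. Condition (H2) follows from Lemma \ref{crit} and the first identity in \eqref{caso}. Condition (H3) follows from the convergence of $\Psi_0$ and $\Psi_{-1}$, since $(x-y)^{-1}$ is bounded and continuous on $A\times B$.

It remains to evaluate \eqref{half}. With $\Delta=4t(1-t)-(1-2x)^2$, we find
\[
Re^{\ii\theta}=\frac{1-2x+\ii\sqrt\Delta}{2(1-t)},\qquad
\sin\kappa=\frac{\sqrt\Delta}{2\sqrt{x(1-x)}},\qquad
\frac{|\im\Omega|}{|\Omega'|}=\frac{\sin\theta}{\theta'}=\frac\Delta{4\sqrt{t(1-t)}}.
\]
These give the stated $z_j$ and $\Lambda_j$, and complete the proof. \qed

\end{document}
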